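\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\lra}{\longrightarrow}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathbf W}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Galois representations with no lift]{Two-dimensional Galois representations\\ with no lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

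\begin{document}

\begin{abstract}
Fix a finite field $k$ of odd characteristic $p$. For a field $K$ and an integer $d$, we study the following question.

$Q(K,d)$: Is every continuous representation $G_K\to \GL_d(k)$ the reduction of a representation over the ring of integers of some $p$-adic field?

The answer is known to be positive for local and global fields. For $d=2$ and arbitrary $K$, lifts are known to exist after an extension of $K$ of degree prime to $p$. We show that this extension cannot be avoided: if $k\neq\F_3$, then $Q(K,2)$ fails for the function field of some curve over $\Q$. We go on to prove that $Q(K,d)$ holds for all fields $K$ only when $d=1$ or $(k,d)=(\F_3,2)$, and we determine the finitely generated fields over which all mod $p$ representations lift. The obstruction in dimension two compares Hodge--Tate--Sen weights with wild ramification at the prime $2$. It rests on the constancy of these weights along a $p$-adic curve, which we prove for representations with arbitrary, possibly infinite, ramification.
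\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, and let $K$ be a field with absolute Galois group $G_K$. Our subject is the existence, for a continuous representation
$$\bar\rho:G_K\lra \GL_d(k),$$
of a lift to characteristic zero in the widest sense. The coefficient ring of the lift may be ramified over the ring of Witt vectors $\W(k)$, and the lift itself may be ramified at infinitely many places of $K$.

Dimension two is the classical case. By an argument of Khare and Serre \cite{K}, reducible two-dimensional representations lift to $\W(k)$ over any field. De Clercq and Florence \cite[Theorem 6.1]{DCF} proved that all two-dimensional representations lift modulo $p^2$, and that they lift to $\W(k)$ \emph{stably}, that is, over an extension of $K$ of degree prime to $p$. Whether they lift over $K$ itself was left open. In arbitrary dimension, Luo recently constructed lifts over all local fields \cite{L1} and all global fields \cite{L2}.

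In the other direction, Merkurjev and Scavia \cite{MS1,MS2} found representations with no lift modulo $p^2$, in every dimension $d\geq 3$ for $p$ odd. Further examples are due to Scavia over global fields \cite{Sca}, and to De Clercq over fields of iterated Laurent series \cite{DC}. These results do not rule out lifts with ramified coefficients: Scavia's examples do lift, by Luo's theorem. As far as we know, no Galois representation without any lift to characteristic zero had been exhibited, in any dimension.

We prove the following statements, for every odd prime $p$.
\begin{enumerate}[label=\alph*)]
\item If $k\neq \F_3$, the function field $K$ of some curve over $\Q$ has a surjective representation $G_K\lra\GL_2(k)$ with no lift to characteristic zero (Theorem \ref{main}).
\item All $d$-dimensional representations over $k$, of all absolute Galois groups, lift to characteristic zero if and only if $d=1$ or $(k,d)=(\F_3,2)$ (Theorem \ref{classif}).
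\item A finitely generated field of characteristic $\neq p$ which is neither finite nor global, such as $\Q(t)$, has a three-dimensional mod $p$ representation with no lift to characteristic zero (Theorem \ref{fg}). Luo's theorem is thus optimal.
\end{enumerate}

Statement a) is the main one. Since the representation lifts stably, it cannot be obstructed by a class in the cohomology of a $p$-primary module, and we use an invariant of another nature. The curve has two distinguished rational points. At the first, any lift has infinite unipotent monodromy, so its two Sen weights differ by $1$. At the second, inertia acts by a reflection, so any lift is a sum of two characters. We follow their ratio along a path of $2$-adic absolute values, on which the reflection belongs to wild inertia, up to a point where the two characters get exchanged. This forces the ratio to have finite order, so the two weights are equal.

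To reach a contradiction, we show that Sen weights do not depend on the point (Theorem \ref{const}). For local systems, this is a theorem of Shimizu \cite{Sh}, which builds on work of Liu and Zhu \cite{LZ}. An infinitely ramified representation need not define a local system on any open subset of the curve, so we work instead with one absolute value at a time. We rely on the method of Tate and Sen \cite{T,Sen,BC}, and on its extension to imperfect residue fields by Hyodo \cite{Hy} and Brinon \cite{Br}. Proposition \ref{horizontal} is a first-order version of Shimizu's argument.

Two questions are not addressed here: the case $p=2$, and the existence of lifts modulo a fixed power $p^r$, $r\geq 3$, for two-dimensional representations.

Section \ref{SLift} contains definitions and two elementary lemmas. The constancy of weights is proved in section \ref{SSen}. In section \ref{SLocal}, we describe local conditions on $\bar\rho$ that determine the weights of all its lifts. We realize them on curves over $\Q$ in section \ref{SCurve}, and deduce the results in section \ref{SApp}.

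\section{Lifts, weights and segments}\label{SLift}

From now on, $p$ is odd. We write $\chi$ for the $p$-adic cyclotomic character and $\log$ for the $p$-adic logarithm on $\overline\Z_p^\times$, whose kernel consists of the roots of unity. Curves are smooth, projective and geometrically connected. Representations are continuous. Seminorms are multiplicative and non-archimedean, and the norm of a matrix is the maximum of the norms of its entries. Over a valued field, the Gauss seminorm of radius $r\geq 0$ is $|\sum a_iT^i|_r=\max |a_i|r^i$.

\begin{defi}
A \emph{lift to characteristic zero}, or simply a \emph{lift}, of $\bar\rho:G_K\lra\GL_d(k)$ is a representation $\rho:G_K\lra \GL_d(\cO)$ reducing to $\bar\rho$, where $\cO$ is the ring of integers of a finite extension $E$ of $\W(k)[\frac1p]$.
\end{defi}

\begin{rem}
A complete Noetherian local $\W(k)$-algebra with finite residue field, in which $p$ is not nilpotent, has a local homomorphism to some $\cO$. Allowing such coefficient rings would thus make no difference.
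\end{rem}

The kernel of reduction on $\GL_d(\cO)$ is a pro-$p$ group. Hence $\rho$ and $\bar\rho$ have the same kernel on any closed subgroup of order prime to $p$. We use this freely.

\begin{lem}\label{hom}
Let $\Delta$ be the absolute Galois group of $\Q((u))$, or of a complete valued field with residue field $\F_2$ or $\F_2(u)$. Every continuous homomorphism $\Delta\lra E$ is a multiple of $\log\chi$.
\end{lem}

\begin{proof}
For a valuation of residue characteristic $\neq p$, the maximal pro-$p$ quotient of inertia is a product of copies of $\Z_p(1)$. A homomorphism to $E$ therefore kills inertia, as soon as $\chi$ is non-trivial on the decomposition group. In the first case, our homomorphism thus factors through $G_\Q$ and is unramified outside $p$, and the Kronecker--Weber theorem applies. In the second case, it factors through $G_{\F_2}=\pi_1(\mathbb P^1_{\F_2})$, which is generated by Frobenius, and $\log 2\neq0$.
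\end{proof}

Let $X$ be a curve over $\Q_p$, let $V$ be a finite-dimensional $\Q_p$-representation of $G_{\Q_p(X)}$, and let $x\in X(\Q_p)$. A decomposition group $G_x$ is a split extension of $G_{\Q_p}$ by the inertia group $I_x=\widehat\Z(1)$. Choosing a section, we get a representation of $G_{\Q_p}$, whose Sen operator has characteristic polynomial in $\Q_p[Y]$ \cite{Sen}.

\begin{defi}
The set of roots of this polynomial is the set of \emph{weights} of $V$ at $x$. It is denoted by $W_x(V)$. Our convention is that $\chi$ has weight $1$.
\end{defi}

The Sen polynomial only depends on the semisimplification, and is unchanged by restriction to an open subgroup. By Grothendieck's monodromy theorem, $I_x$ acts on the semisimplification of $V|_{G_x}$ through a finite quotient. Hence $W_x(V)$ does not depend on the section. For a curve over $\Q$ and a representation over $E$, we define weights by extending scalars on the curve to $\Q_p$, and by viewing the representation as a $\Q_p$-vector space.

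\begin{defi}
Let $A$ be a discrete valuation ring, with fraction field $K$ of characteristic zero. A \emph{segment} for $A$ is a family $(y_r)_{0\leq r\leq R}$ of seminorms on $A$, such that $r\mapsto y_r(a)$ is continuous for all $a\in A$, the kernel of $y_0$ is the maximal ideal, and $y_r$ is a norm for $r>0$.
\end{defi}

Given a segment, let $\overline A$ be the integral closure of $A$ in $\overline K$. Let $Z$ be the set of pairs $(r,z)$, where $z$ is a seminorm on $\overline A$ extending $y_r$. We write such a pair as $z$, and say that it lies above $r$. For the topology of pointwise convergence, $Z$ is compact, because an integral element has bounded norm. The group $G_K$ acts continuously on $Z$, and transitively on the fibres of $Z\lra[0,R]$. Let $D_z$ be the stabilizer of $z$. For $r>0$, it is the absolute Galois group of the completion of $K$ at $y_r$. For $r=0$, it is an extension of the corresponding group for the residue field of $A$ by the inertia group of $A$.

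\begin{lem}\label{spread}
Let $z_0\in Z$ lie above $r_0$, and let $\Omega\subset G_K\times Z$ be an open set containing $D_{z_0}\times\{z_0\}$. For every $r$ close enough to $r_0$, there is a $z$ above $r$ such that $D_z\times\{z\}\subset\Omega$.
\end{lem}

\begin{proof}
The set of pairs $(g,z)\notin\Omega$ with $gz=z$ is compact. Its image in $Z$ is thus closed, and it misses $z_0$. The map $Z\lra[0,R]$ is a continuous surjection of compact spaces whose fibres are the orbits, so it is open. The claim follows.
\end{proof}

\section{Constancy of Sen weights}\label{SSen}

Until Theorem \ref{const}, we take $K=\Q_p(T)$ and $A=\Q_p[T]_{(T)}$, with the segment of Gauss seminorms $(|\cdot|_r)_{0\leq r\leq1}$. We fix a representation $\rho:G_K\lra\GL_n(\Z_p)$, trivial on the prime-to-$p$ part of inertia at $T=0$.

Choose compatible roots $\zeta_{p^i}$ and $T^{1/p^j}$. For $0\leq i,j\leq\infty$, put $F_i=\Q_p(\zeta_{p^i})$ and $K_{i,j}=F_i(T^{1/p^j})$. Let $\Gamma=\Gal(K_{\infty,\infty}/K)$, and define $e:\Gamma\lra\Z_p$ by $g(T^{1/p^j})=\zeta_{p^j}^{e(g)}T^{1/p^j}$. For $m\geq1$, let $\tau_m,\gamma_m\in\Gamma$ be given by
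$$e(\tau_m)=p^m,\quad\chi(\tau_m)=1,\qquad e(\gamma_m)=0,\quad \chi(\gamma_m)=(1+p)^{p^{m-1}}.$$
They generate $\Gamma_m=\Gal(K_{\infty,\infty}/K_{m,m})$, and $\gamma_m\tau_m\gamma_m^{-1}=\tau_m^{\chi(\gamma_m)}$.

Let $z\in Z$ lie above $r$. The Gauss seminorm $|\sum a_\nu T^\nu|=\max|a_\nu|r^\nu$, with $a_\nu\in F_\infty$ and $\nu\in\Z[\frac1p]$, is invariant under $\Gamma$. It is therefore the restriction of $z$ to $\overline A\cap K_{\infty,\infty}$, and $D_z\lra\Gamma$ is onto. Let $H$ be its kernel. Let $C$ be the completed fraction field of $\overline A/\Ker(z)$, and let $\Lambda_{i,j}\subset C$ be the closure of the image of $\overline A\cap K_{i,j}$. For $r>0$, this is the completion of $K_{i,j}$, since $1/T=\lim 1/(T-p^s)$. Likewise, $\overline A$ is dense in $C$. For $r=0$, the group $H$ acts on $C$ with kernel the prime-to-$p$ inertia. This kernel is killed by $\rho$, and we tacitly divide $H$ by it.

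Call $(\Lambda,\gamma,\Lambda_0)$ a \emph{Tate triple with constant $c$} if the following holds. The field $\Lambda$ is complete, and $\gamma$ is an isometric automorphism fixing the closed subfield $\Lambda_0$. There is a $\Lambda_0$-linear projection $R:\Lambda\lra\Lambda_0$ of norm $\leq c$, commuting with $\gamma$. On $\Ker(R)$, the operator $\gamma-1$ has an inverse of norm $\leq c$.

\begin{lem}\label{TS}
There are constants $c\geq p$ and $m_0$, depending only on $p$, with the following properties for all $m\geq m_0$. Put $\delta=c^{-6}$.
\begin{enumerate}
\item For $j\leq\infty$, $(\Lambda_{\infty,j},\gamma_m,\Lambda_{m,j})$ is a Tate triple with constant $c$.
\item If $r>0$, so is $(\Lambda_{\infty,\infty},\tau_m,\Lambda_{\infty,m})$, and its projection commutes with $\gamma_m$.
\item One has $C^H=\Lambda_{\infty,\infty}$ and $H^1(H,C)=0$. For every continuous cocycle $U:H\lra\GL_n(C)$, there is a $Q\in\GL_n(C)$ with $Q^{-1}U_h\,h(Q)=1$ for all $h$. If $|U_h-1|\leq\eps\leq\delta$ for all $h$, one can take $|Q-1|\leq c\eps$.
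\end{enumerate}
\end{lem}

\begin{proof}
For $r=0$, statement (1) is Tate's theorem on the normalized traces $\widehat F_\infty\lra F_m$, with constants independent of $m$ (\cite[\S3.1]{T}, \cite[\S4.1]{BC}). For $r>0$, write an element of $K_{\infty,j}$ as $f/g$, where $g$ has coefficients in $\Q_p$. Apply Tate's operators to the coefficients of $f$. The formula for the Gauss norm shows that the bounds are preserved.

For (2), write elements as $f/g$ with $g\in F_\infty[T^{1/p^m}]$, and let $R$ keep the monomials $T^\nu$ of $f$ with $\nu\in p^{-m}\Z$. On any other monomial, $\tau_m-1$ acts by $\zeta-1$, for a $p$-power root of unity $\zeta\neq1$. Now $|\zeta-1|^{-1}\leq p$.

For (3), we check that $\Lambda_{\infty,\infty}$ is perfectoid. This is known for $r=0$. For $r>0$, an element of $K_{\infty,\infty}$ of norm $\leq1$ is a quotient $f/g$ of Laurent polynomials, with $|f|\leq1=|g|$. Every monomial of norm $\leq 1$ is a $p$-th power modulo $p$, because $\widehat F_\infty$ is perfectoid. So the same holds for $f/g$. A finite extension of a perfectoid field is almost \'etale \cite{Sch}. It thus contains elements of trace $1$ and of norm arbitrarily close to $1$. This is condition (TS1) of \cite{BC}, and the statement on small cocycles is \cite[Corollaire 3.2.2]{BC}. An arbitrary cocycle is small on an open normal subgroup, and Hilbert's theorem 90 handles the finite quotient. The vanishing of $H^1(H,C)$ is the analogous additive statement, and $C^H=\Lambda_{\infty,\infty}$ is the Ax--Sen--Tate theorem.
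\end{proof}

The next lemma is standard. We include the proof to keep track of constants.

\begin{lem}\label{decomplete}
Let $(\Lambda,\gamma,\Lambda_0)$ be a Tate triple with constant $c$. Let $M,M'\in\GL_n(\Lambda_0)$ be within distance $\delta$ of $1$.
\begin{enumerate}
\item If $U\in\GL_n(\Lambda)$ and $|U-M|\leq\eps\leq\delta/c$, there is a $Q$ with $|Q-1|\leq c^2\eps$, such that $U'=Q^{-1}U\gamma(Q)$ lies in $\GL_n(\Lambda_0)$ and $|U'-M|\leq c\eps$.
\item If $B\in M_n(\Lambda)$ and $M\gamma(B)=BM'$, then $B\in M_n(\Lambda_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $V=U-M$ and $S=(1-\gamma)^{-1}(1-R)V$, so that $|S|\leq c^2\eps$. Then $(1+S)^{-1}U\gamma(1+S)$ differs from $M+R(V)$ by at most $|S|\max(\delta,|S|)\leq c^{-3}\eps$. Iterating gives (1). In (2), the matrix $B'=(1-R)B$ satisfies the same equation as $B$. Hence $|B'|\leq c|(\gamma-1)B'|\leq c\delta|B'|$, and $B'=0$.
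\end{proof}

A matrix $P\in\GL_n(C)$ defines a cocycle $U_g=P^{-1}\rho(g)g(P)$ on $D_z$. If $U$ is trivial on $H$, it is a cocycle $\Gamma\lra\GL_n(\Lambda_{\infty,\infty})$.

\begin{defi}
We say that $P$ is a \emph{Sen frame} of level $m\geq m_0$ if $U$ is trivial on $H$, and $U_{\gamma_m}$ belongs to $\GL_n(\Lambda_{m,\infty})$ and is within distance $\delta$ of $1$. We then put $\Theta=\log(U_{\gamma_m})/\log\chi(\gamma_m)$, and denote by $S_z$ its characteristic polynomial.
\end{defi}

Sen frames exist, by Lemmas \ref{TS}(3) and \ref{decomplete}(1). A frame of level $m$ is also of level $m+1$, with the same $\Theta$. By Lemma \ref{decomplete}(2), two frames of level $m$ give conjugate matrices $U_{\gamma_m}$. So $S_z$ is well defined. For $r=0$, its set of roots is $W_0(\rho)$.

\begin{prop}\label{horizontal}
The coefficients of $S_z$ lie in $F_\infty$.
\end{prop}

\begin{proof}
We may assume that $r>0$.

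\emph{Step 1: descent to $\Lambda_{m,m}$.} Choose $P$ such that $U$ is trivial on $H$. Then choose $m$ so large that $|U_g-1|\leq\delta/c^5$ on $\Gamma_m$ and $|\chi(\gamma_m)-1|\leq\delta$. Write $\tau=\tau_m$, $\gamma=\gamma_m$ and $a=\chi(\gamma)$. By Lemma \ref{decomplete}(1) for $\tau$, we may assume that $U_\tau\in\GL_n(\Lambda_{\infty,m})$. The relation $\tau\gamma=\gamma\tau^{1/a}$ gives
$$U_\tau\,\tau(U_\gamma)=U_\gamma\,\gamma(U_\tau)^{1/a},$$
so that $U_\gamma\in\GL_n(\Lambda_{\infty,m})$ by Lemma \ref{decomplete}(2). Applying Lemma \ref{decomplete}(1) to the triple $(\Lambda_{\infty,m},\gamma,\Lambda_{m,m})$, we may further assume that $U_\gamma\in\GL_n(\Lambda_{m,m})$. The matrix $N=\log U_\tau$ now satisfies $U_\gamma\gamma(N)=N(aU_\gamma)$. Hence it has entries in $\Lambda_{m,m}$, by Lemma \ref{decomplete}(2).

Put $\Lambda=\Lambda_{m,m}$. We have obtained a Sen frame for which $U:\Gamma_m\lra\GL_n(\Lambda)$ is a homomorphism. From $U_\gamma NU_\gamma^{-1}=aN$ we get $[\Theta,N]=N$.

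The derivation $\partial=T\frac d{dT}$ extends continuously to $\Lambda$, and then uniquely to its algebraic closure. Its kernel on $\Lambda$ is $F_m$. Indeed, expanding rational functions on thin annuli $r'<|T|<r$ embeds $\Lambda$ isometrically into the space of series $\sum a_\nu T^\nu$, for the norm $\sup|a_\nu|r^\nu$, and $\partial$ acts termwise. It thus suffices to show that $\partial\lambda=0$ for every eigenvalue $\lambda$ of $\Theta$.

Fix $j\geq0$, and let $\phi$ act by $(\partial\lambda)^j$ on the generalized $\lambda$-eigenspace of $\Theta$. By Galois invariance, $\phi\in M_n(\Lambda)$. It commutes with $\Theta$. It also commutes with $N$, because $N$ shifts eigenvalues by $1$ and $\partial(\lambda+1)=\partial\lambda$. So $\phi$ commutes with all $U_g$, $g\in\Gamma_m$. Put $b=\tr(\phi\,\partial\Theta)$. A change of basis alters $\partial\Theta$ by a commutator with $\Theta$, which does not affect $b$. Using a triangular form, we find that $b=\sum_\lambda(\partial\lambda)^{j+1}$, with multiplicities. We will prove that $b=0$. As $j$ is arbitrary, this implies that all $\partial\lambda$ vanish.

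\emph{Step 2: a section of Fontaine's thickening.} Let $C^\flat$ be the tilt of $C$. Let $p^\flat$, $T^\flat$ and $\zeta^\flat$ in $C^\flat$ be given by compatible roots of $p$, $T$ and $1$, the last two being those fixed above. Put $\xi=[p^\flat]-p$, and consider the Banach ring
$$B=B_{\mathrm{dR}}^+/\mathrm{Fil}^2=\W(\cO_{C^\flat})[\tfrac1p]/(\xi^2).$$
It has a continuous action of $D_z$, and an equivariant surjection onto $C$ with kernel $Ct$, where $t=[\zeta^\flat]-1$ and $g(t)=\chi(g)t$ \cite{Fo}. Let $B^\circ$ be the bounded subring generated by $\W(\cO_{C^\flat})$ and $\xi/p$. It surjects onto $\cO_C$ with square-zero kernel, and it contains the unit $[p^\flat]/p$.

Define $s:\Q_p[T^{\pm1}]\lra B$ by $s(T)=[T^\flat]$. If $|p^iT^l|\leq1$, then
$$s(p^iT^l)=([p^\flat]/p)^{-i}\,[(p^\flat)^i(T^\flat)^l]\in B^\circ.$$
Thus Laurent polynomials of norm $\leq 1$ map to $B^\circ$, and those of norm $1$ map to units of $B^\circ$. It follows that $s$ extends continuously to $\Lambda_{0,0}$. It then extends uniquely to the finite extension $\Lambda$, as a ring homomorphism lifting the inclusion $\Lambda\subset C$. Let $D$ be the preimage of $\Gamma_m$ in $D_z$. For $g\in D$ and $f\in\Lambda$, we have
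$$g(s(f))=s(f)+e(g)\,\partial f\;t.$$
Indeed, both sides are continuous homomorphisms lifting the inclusion, and they agree on $T$.

\emph{Step 3: a trace identity.} Lift $P$ to $\widetilde P\in\GL_n(B)$. For $g\in D$, write
$$\widetilde P^{-1}\rho(g)g(\widetilde P)=(1+Y_g\,t)\,s(U_g),\qquad Y_g\in M_n(C).$$
The left side is a cocycle, which translates into
$$Y_{gh}=Y_g+U_g\big(\chi(g)g(Y_h)+e(g)\,\partial U_h\,U_h^{-1}\big)U_g^{-1}.$$
The map $h\mapsto\tr(\phi\,\partial U_h\,U_h^{-1})$ is a continuous homomorphism $\Gamma_m\lra\Lambda$. It kills $\tau$, a power of which is a commutator. On $\gamma$ it takes the value $b\log\chi(\gamma)$, since $\phi$ commutes with $\Theta$. The continuous function $\nu(g)=\tr(\phi Y_g)$ therefore satisfies
\begin{equation}\label{cob}
\nu(gh)=\nu(g)+\chi(g)g(\nu(h))+b\,e(g)\log\chi(h).
\end{equation}
On $H$, it is a cocycle. Changing $\nu$ by a coboundary, we may assume that it vanishes on $H$. Then it factors through $\Gamma_m$, with values in $\Lambda_{\infty,\infty}$. The projections of Lemma \ref{TS} compose to an equivariant projection $\Lambda_{\infty,\infty}\lra\Lambda$. Applying it, we may assume that $\nu$ takes values in $\Lambda$, on which $\Gamma_m$ acts trivially. Now \eqref{cob} gives
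$$\nu(\gamma\tau)=\nu(\gamma)+a\nu(\tau),\qquad \nu(\tau^a\gamma)=a\nu(\tau)+\nu(\gamma)+b\,ap^m\log a.$$
Since $\gamma\tau=\tau^a\gamma$, we conclude that $b=0$.
\end{proof}

Any two points of $Z$ above $r$ are conjugate over $K_{\infty,\infty}$. The polynomial $S_z\in F_\infty[Y]$ thus depends only on $r$. Denote it by $S_r$.

\begin{prop}\label{segconst}
The polynomial $S_r$ does not depend on $r\in[0,1]$.
\end{prop}

\begin{proof}
As $\overline\Q_p$ is totally disconnected, it is enough to prove continuity at a given $r_0$. Choose $z_0$ above $r_0$, and a Sen frame of level $m$ at $z_0$. Let $\Sigma_0\in\overline\Q_p[Y]$ be the characteristic polynomial of $U_{\gamma_m}$, and let $0<\eps\leq\delta/c^2$.

Approximate the frame by a matrix $P$ over $\overline A$, and $U_{\gamma_m}$ by a matrix $M$ over $\overline A\cap K_{m,\infty}$. Write $\Sigma_M$ for the characteristic polynomial of $M$. Raising $m$ beforehand, we may assume that $|M-1|<\delta$ at $z_0$. Put $U_g=P^{-1}\rho(g)g(P)$. Consider the following conditions on $(g,z)\in G_K\times Z$, with all norms taken at $z$.
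\begin{itemize}
\item $\det P\neq0$, $|M-1|<\delta$ and $|\Sigma_M-\Sigma_0|<\eps$.
\item If $g$ maps to $1\in\Gamma$, then $|U_g-1|<\eps$.
\item If $g$ maps to $\gamma_m\in\Gamma$, then $|U_g-M|<\eps$.
\end{itemize}
They define an open set, which contains $D_{z_0}\times\{z_0\}$ if the approximations are good enough. By Lemma \ref{spread}, for $r$ near $r_0$ they hold on $D_z\times\{z\}$, for some $z$ above $r$.

At $z$, correct $P$ first by Lemma \ref{TS}(3), then by Lemma \ref{decomplete}(1). We get a Sen frame of level $m$ with $|U_{\gamma_m}-M|\leq c^2\eps$. The characteristic polynomial of this matrix $U_{\gamma_m}$ is within $c^2\eps$ of $\Sigma_0$. Its roots are the numbers $\chi(\gamma_m)^\lambda$, where $\lambda$ runs over the roots of $S_r$. Since $m$ is fixed and $\eps$ is arbitrary, $S_r$ tends to $S_{r_0}$ as $r$ tends to $r_0$.
\end{proof}

\begin{thm}\label{const}
Let $X$ be a curve over $\Q_p$, and let $V$ be any finite-dimensional $\Q_p$-representation of $G_{\Q_p(X)}$. Then $W_x(V)=W_{x'}(V)$ for all $x,x'\in X(\Q_p)$.
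\end{thm}

\begin{proof}
Assume first that $X=\mathbb P^1$, $x=0$ and $x'=\infty$. Replacing $T$ by a root of $T$ does not change the weights. So we may assume that the prime-to-$p$ parts of inertia at $0$ and $\infty$ act trivially. Choose a stable lattice, and apply Proposition \ref{segconst} to the coordinates $T$ and $1/T$. The two segments meet at $r=1$, where the notion of Sen frame is the same for both coordinates. Hence $W_0(V)=W_\infty(V)$.

In general, for $x\neq x'$, Riemann--Roch provides a function $T$ on $X$ with a pole at $x'$, and whose only zero is $x$. Let $V'$ be the representation of $G_{\Q_p(T)}$ induced by $V$. The cover is totally ramified above $0$. On an open subgroup of $G_0$, the representation $V'$ is thus a sum of conjugates of $V$ by elements of inertia, and $W_0(V')=W_x(V)$. On $G_{x'}$, it contains $V$, so $W_{x'}(V)\subset W_\infty(V')$. We get $W_{x'}(V)\subset W_x(V)$, and conclude by symmetry.
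\end{proof}

\section{Cusps and dihedral segments}\label{SLocal}

Put $\Pi=G_{\Q((u))}=\widehat\Z(1)\rtimes G_\Q$. Let $\iota_1$ generate the pro-$p$ part of $\widehat\Z(1)$. Fix a decomposition group at $2$ in $G_\Q$. In it, choose a Frobenius element $\varphi$, and a generator $\iota_2$ of a $p$-Sylow subgroup of inertia. Let $\kappa_u,\kappa_2:\Pi\lra\F_p(1)$ be the Kummer cocycles of $u$ and $2$. We normalize so that $(\kappa_u,\kappa_2)$ takes the values $(1,0)$ and $(0,1)$ on $\iota_1$ and $\iota_2$.

The next two representations of $\Pi$ are tame at $2$, and unipotent on $\iota_1$ and $\iota_2$. For any lift $\rho$, the matrices $\rho(\iota_1)$ and $\rho(\iota_2)$ thus commute, and $\rho(\varphi)$ conjugates each of them to its square. Their eigenvalues are $p$-power roots of unity.

\begin{lem}\label{cusp}
Assume that $k\neq\F_3$. Take $\lambda=0$ if $p\geq5$, and $\lambda\in k\setminus\F_3$ if $p=3$. Let $\rho$ be a lift of
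$$\sigma=\begin{pmatrix}\bar\chi&\kappa_u+\lambda\kappa_2\\0&1\end{pmatrix}:\Pi\lra\GL_2(k).$$
Then $\End(\rho)$ contains the character $\chi$.
\end{lem}

\begin{proof}
If $\rho(\iota_1)$ has infinite order, the logarithm of its unipotent part spans a line on which $\Pi$ acts by $\chi$. Assume that it has finite order. Since it is not scalar, it has two distinct eigenvalues. It is conjugate to its $a$-th power for all $a\in\Z_p^\times$. The eigenvalues must then be the primitive cube roots of unity, and $p=3$. The matrix $\rho(\iota_2)$ lies in the same maximal torus, so it has finite order too. The image of $\langle\iota_1,\iota_2\rangle$ in $\PGL_2(\cO)$ is a finite subgroup of a one-dimensional torus, hence is cyclic. But its reduction is isomorphic to $\F_3\oplus\F_3\lambda$, a contradiction.
\end{proof}

\begin{lem}\label{cusp3}
Let $p=3$, and let $\rho$ be a lift of
$$\sigma'=\begin{pmatrix}\bar\chi&\kappa_u&\kappa_2\\0&1&0\\0&0&1\end{pmatrix}:\Pi\lra\GL_3(\F_3).$$
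Then the semisimplification of $\rho$ is $\eta\otimes(\chi\oplus\psi\oplus1)$, for characters $\eta$ and $\psi$ with $\psi$ of finite order.
\end{lem}

\begin{proof}
The three characters of $\langle\iota_1,\iota_2\rangle$ occurring in $\rho$ are permuted by squaring. If they are not all trivial, they are $1,\theta,\theta^{-1}$, with $\theta$ of order $3$. Then $\rho(\langle\iota_1,\iota_2\rangle)$ is cyclic, whereas its reduction is not. So the matrices $\rho(\iota_j)$ are unipotent. Their logarithms $N_1,N_2$ are integral, and reduce to the elementary matrices $E_{12},E_{13}$. They are thus linearly independent, and their common kernel is a line $\ell$.

Conjugation by $\rho(\varphi)$ acts on $\langle N_1,N_2\rangle$ by $2$. If some $N$ in this plane had $N^2\neq0$, the plane would be $\langle N,N^2\rangle$, and $N^2$ would be multiplied by $4$. Hence all elements of the plane have square zero and rank $\leq1$. Since $N_1$ and $N_2$ have different kernels, they have the same image, which is $\ell$. So $(N_1,N_2)$ is an isomorphism $E^3/\ell\lra\ell^2$, and $\varphi$ acts on $E^3/\ell$ by a scalar.

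The flag $\ell\subset\Ker(N_1)$ is stable under $\Pi$, with graded characters of the form $\eta\chi$, $\eta\psi$, $\eta$. We have just seen that $\psi(\varphi)=1$, while $\chi(\varphi)=2$. By Lemma \ref{hom}, $\log\psi=0$.
\end{proof}

We turn to the condition that forces equal weights. In $\GL_2(k)$, the involutions
$$\alpha=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\beta=\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
generate a dihedral group of order $8$. Let $K$ be the function field of a curve $X$ over $\Q$, and let $L/K$ be a Galois extension with group $\GL_2(k)$.

\begin{defi}\label{dihedral}
A \emph{dihedral segment} at $x\in X(\Q)$ consists of a place of $L$ above $x$, with residue field $\Q$ and inertia group $\langle\alpha\rangle$, and of a segment $(y_r)_{0\leq r\leq R}$ for its valuation ring, with $R>0$, satisfying the following.
\begin{enumerate}
\item The seminorm $y_0$ induces the $2$-adic absolute value on the residue field.
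\item For $r>0$, the residue field of $y_r$ is isomorphic to $\F_2$ or $\F_2(u)$, and $y_r(\alpha(f)-f)<y_r(f)$ for all $f\in L^\times$.
\item The absolute value $y_R$ is fixed by $\beta$.
\end{enumerate}
\end{defi}

\begin{prop}\label{wild}
Assume that there is a dihedral segment at $x$, and let $\rho$ be a lift of $\bar\rho:G_K\lra\Gal(L/K)=\GL_2(k)$. On a decomposition group at $x$, the representation $\rho$ is a sum of two characters, whose ratio has finite order.
\end{prop}

\begin{proof}
The pro-$2$ part of inertia at $x$ is normal in $G_x\simeq\Pi$. Its image under $\rho$ has order $2$ and is not scalar. So $\rho|_{G_x}$ is a sum of two characters. By Lemma \ref{hom}, their ratio $\psi_0$ satisfies $\log\psi_0=w_0\log\chi$, for some $w_0\in E$. We have to show that $w_0=0$.

Form the space $Z$ for the given segment of $L$, so that the groups $D_z$ lie in $G_L$. Let $z$ lie above $r>0$. Let $\widetilde D_z$ be its decomposition group in $G_K$, and let $P_z\subset\widetilde D_z$ be the wild inertia group. This is a normal pro-$2$ subgroup. By condition (2), it contains an element $\tilde\alpha$ above $\alpha$. For $g\in D_z$, the commutator $[g,\tilde\alpha]$ lies in $P_z\cap G_L$, hence in $\Ker(\rho)$. So $\rho(D_z)$ commutes with the non-scalar involution $\rho(\tilde\alpha)$, and $\rho|_{D_z}$ is again a sum of two characters. By Lemma \ref{hom}, their ratio $\psi_z$ satisfies $\log\psi_z=w_r\log\chi$. Up to sign, $w_r\in E$ depends only on $r$.

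For $g\in G_L$, let $q(g)$ be the square of the logarithm of the ratio of the eigenvalues of $\rho(g)$. This is a continuous function of $g$, and for all $z$ above $r\in[0,R]$,
$$q(g)=w_r^2\,(\log\chi(g))^2\qquad(g\in D_z).$$
Fix $r_0$ and $\eps>0$. By Lemma \ref{spread}, for $r$ near $r_0$ and some $z$ above $r$, we have $|q(g)-w_{r_0}^2(\log\chi(g))^2|<\eps$ on $D_z$. By conditions (1) and (2), $D_z$ contains an element with $\chi(g)=2$. Hence $|w_r^2-w_{r_0}^2|\,|\log2|^2<\eps$. The map $r\mapsto w_r^2$ is thus continuous, with values in a totally disconnected space. It is therefore constant.

Finally, let $z$ lie above $R$. By condition (3), $\widetilde D_z$ contains an element $\tilde\beta$ above $\beta$. The commutator $[\tilde\beta,\tilde\alpha]$ lies in $P_z$. Its image under $\rho$ is an involution reducing to $-1$, so it equals $-1$. Thus $\rho(\tilde\beta)$ exchanges the two eigenlines of $\rho(\tilde\alpha)$, and
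$$\psi_z(\tilde\beta g\tilde\beta^{-1})=\psi_z(g)^{-1}\qquad(g\in D_z).$$
Since $\chi$ is invariant under conjugation, $w_R=-w_R$. Hence $w_R=0$, and $w_0=0$.
\end{proof}

\section{Construction of the curves}\label{SCurve}

\begin{prop}\label{curve}
Let $G$ be a finite group, and let $\sigma_1,\dots,\sigma_m:\Pi\lra G$ be continuous homomorphisms. There are a curve $X$ over $\Q$ with function field $K$, a Galois extension $L/K$ with group $G$, and points $x_1,\dots,x_m\in X(\Q)$, such that $G_K\lra G$ restricts to $\sigma_i$ on a decomposition group $G_{x_i}\simeq\Pi$.

If $G=\GL_2(k)$, one can require moreover that there be a dihedral segment at some point $x\in X(\Q)$.
\end{prop}

\begin{proof}
\emph{Step 1: the points $x_i$.} Put $N=|G|$, and embed $G$ into the symmetric group $S_N$ by left translation. For $1\leq i\leq m$, choose a monic separable polynomial $f_i\in\Q((t-i))[Y]$ of degree $N$, whose roots are indexed by $G$ and permuted by $\Pi$ through $\sigma_i$. Choose also a monic $f_{-1}\in\Q[Y]$ of degree $N$, with Galois group $S_N$. By Krasner's lemma, these Galois actions are unchanged by small $(t-i)$-adic perturbations. Let $f\in\Q(t)[Y]$ be monic of degree $N$, and close enough to $f_i$ at $t=i$, for each $i\in\{-1,1,\dots,m\}$. Call such an $f$ \emph{admissible}. It exists, by weak approximation.

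The splitting field $L$ of $f$ over $\Q(t)$ has group $S_N$. Index the roots of $f$ in $L$ as $(\eta_g)_{g\in G}$, and put $K=L^G$. Since the group is all of $S_N$, every indexing by $G$ of the roots of $f$, in an extension of $\Q(t)$, comes from an embedding of $L$. At $t=i\geq 1$, we get an embedding $K\subset\Q((t-i))$, which defines the required point $x_i$. Having a rational place, $K$ is the function field of a geometrically connected curve. (If $m=0$, add a trivial $\sigma_1$.) This proves the first assertion.

\emph{Step 2: a model of a dihedral segment.} Let $G=\GL_2(k)$. Make $\Delta=\langle\alpha,\beta\rangle$ act on $\Q(v)$ by
$$\alpha(v)=\frac v{2v-1},\qquad\beta(v)=\frac{2v-1}{2v-2}.$$
These are involutions whose product has order $4$, so the action is well defined and faithful. The orbit of the point $v=0$ is $\{0,\frac12,1,\infty\}$, and its stabilizer is $\langle\alpha\rangle$. By L\"uroth's theorem, $\Q(v)^\Delta=\Q(t)$, where $t$ may be taken to vanish at $v=0$, necessarily to order $2$.

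Consider the Gauss norms on $\Q(v)$ for the $2$-adic absolute value, with $|2|=\frac12$. Put $R=\sqrt2$, and let $\Lambda_r$ be the completion for $|\cdot|_r$. For $0<r\leq R$,
$$\Big|\frac{\alpha(v)}v-1\Big|_r=\Big|\frac{2-2v}{2v-1}\Big|_r=\frac{\max(1,r)}2<1.$$
It follows that $\alpha$ acts isometrically on $\Lambda_r$, and that $|\alpha(a)-a|_r<|a|_r$ for all $a\neq 0$. At $r=R$,
$$|-2v\,\beta(v)-1|_R=\Big|\frac{1-2v^2}{v-1}\Big|_R=\frac1{\sqrt2}<1.$$
The substitution $v\mapsto-1/(2v)$ preserves $|\cdot|_R$, hence so does $\beta$. The residue field of $\Lambda_r$ is $\F_2$ or $\F_2(u)$. By L\"uroth's theorem, the same is true for all its subfields.

\emph{Step 3: inserting the model.} Put $A_0=\Q[v]_{(v)}$, and $\|a\|=\max_{0\leq r\leq R}|a|_r$ for $a\in A_0$. Choose distinct elements $(\xi_g)_{g\in G}$ of $A_0$, such that $h(\xi_g)=\xi_{hg}$ for $h\in\Delta$. For instance, take the conjugates of $1/(v-2)$ and add distinct integers, one for each coset of $\Delta$. The polynomial $f_0=\prod_g(Y-\xi_g)$ has coefficients in $\Q[t]_{(t)}$.

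Choose $J$ such that all the elements $vf_0'(\xi_g)^2$ divide $t^J$ in $A_0$. By weak approximation, there is a $\mu\in\Q[t]_{(t)}[Y]$ of degree $<N$, such that $f_0+t^J\mu$ is admissible. Let $\pi$ be a high power of $(t+1)(t-1)\cdots(t-m)$. Then
$$f=f_0+\omega_M\,t^J\mu,\qquad\omega_M=\frac{2^M}{2^M+\pi},$$
is admissible for all $M$, as $\omega_M$ is congruent to $1$ to high order at the points $t=i$. Since $\pi$ is a unit of $A_0$, the function $r\mapsto|\pi|_r$ has a positive lower bound. So $\|\omega_M\|\to0$ as $M\to\infty$.

Fix $g$, and substitute $Y=\xi_g+f_0'(\xi_g)S$. We get
$$f(Y)=f_0'(\xi_g)^2\big(S+S^2h_1(S)+\omega_M\,v\,h_2(S)\big),$$
where $h_1,h_2\in A_0[S]$ do not depend on $M$. Take $M$ large. The iteration
$$Y\longmapsto Y-f(Y)/f_0'(\xi_g),$$
started at $\xi_g$, is then a contraction both for $\|\cdot\|$ and for the $v$-adic topology. It converges to roots $\eta_{g,r}\in\Lambda_r$ of $f$, uniformly in $r\in(0,R]$, and to a root $\eta_{g,0}\in\Q[[v]]$. For each $r$, these $N$ roots are distinct, because $\eta_{g,r}-\xi_g$ is smaller than all the differences $\xi_g-\xi_{g'}$. We obtain embeddings
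$$j_r:L\lra\Lambda_r\quad(0<r\leq R),\qquad j_0:L\lra\Q((v)),$$
sending $\eta_g$ to $\eta_{g,r}$. The iteration commutes with $\Delta$. Hence every $j_r$ commutes with $\alpha$, and $j_R$ commutes with $\beta$.

The embedding $j_0$ defines a place of $L$ with residue field $\Q$. It is fixed by $\alpha$, and has local degree at most $2$ over $\Q(t)$. So its inertia group is $\langle\alpha\rangle$. Let $A$ be its valuation ring, and $x\in X(\Q)$ the point below it. For $a\in A$, let $y_r(a)=|j_r(a)|_r$ if $r>0$, and let $y_0(a)$ be the $2$-adic absolute value of the residue of $a$. Step 2 gives the conditions of Definition \ref{dihedral}, and it remains to check that $y_r(a)$ is continuous in $r$.

On $(0,R]$, this follows from uniform convergence, because $a$ is a polynomial in the $\eta_g$ with coefficients in $\Q(t)$. The finitely many elements of $A_0$ entering the iteration have no pole on a small closed disc around $v=0$. The iterates converge in the Tate algebra of this disc, and their limit is the series $\eta_{g,0}$. For small $r$, the element $j_r(a)$ is therefore the convergent power series $j_0(a)$. Its Gauss norm tends to $y_0(a)$ as $r\to0$.
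\end{proof}

\section{Consequences for Galois representations and local systems}\label{SApp}

\begin{thm}\label{main}
Let $k\neq\F_3$ be a finite field of odd characteristic. There are a curve over $\Q$, with function field $K$, and a surjective representation
$$\bar\rho:G_K\lra\GL_2(k)$$
with no lift to characteristic zero.
\end{thm}

\begin{proof}
By Proposition \ref{curve}, we can find $\bar\rho$ restricting to the representation $\sigma$ of Lemma \ref{cusp} at a rational point $x_1$, and having a dihedral segment at a rational point $x$. Suppose that $\rho$ is a lift, and put $V=\End(\rho)$. By Lemma \ref{cusp}, $1\in W_{x_1}(V)$. By Proposition \ref{wild}, $G_x$ acts on $V$ through a finite quotient, so $W_x(V)=\{0\}$. This contradicts Theorem \ref{const}.
\end{proof}

In particular, the word ``stably'' cannot be removed from Theorem 6.1 of \cite{DCF}. Nor can it be removed from the geometric form of that result, \cite[Corollary 6.3]{DCF}.

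\begin{coro}
For $k$ as above, some smooth affine curve over $\Q$ carries a $k$-local system of rank two, whose restriction to any non-empty open subset has no lift to characteristic zero.
\end{coro}

\begin{proof}
Take the local system defined by $\bar\rho$, away from its ramification points.
\end{proof}

\begin{thm}\label{classif}
Let $k$ be a finite field of odd characteristic, and let $d\geq1$. The following are equivalent.
\begin{enumerate}
\item For every field $K$, every representation $G_K\lra\GL_d(k)$ lifts to characteristic zero.
\item Either $d=1$, or $k=\F_3$ and $d=2$.
\end{enumerate}
\end{thm}

\begin{proof}
In the cases listed in (2), the reduction map $\GL_d(\W(k))\lra\GL_d(k)$ has a section. For $d=1$, it is the Teichm\"uller lift. For $\GL_2(\F_3)$, it is the classical embedding into $\GL_2(\Z[\sqrt{-2}])\subset\GL_2(\Z_3)$.

Next, we give a counterexample for $(k,d)=(\F_3,3)$. By Proposition \ref{curve}, there is a $\bar\rho$ restricting to the representation $\sigma'$ of Lemma \ref{cusp3} at a point $x_1$, and to its dual at a point $x_2$. Suppose that $\rho$ is a lift, and put $V=\rho^{\otimes3}\otimes(\det\rho)^{-1}$. Lemma \ref{cusp3}, applied to $\rho$ and to its dual, gives
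$$W_{x_1}(V)=\{-1,0,1,2\},\qquad W_{x_2}(V)=\{-2,-1,0,1\}.$$
This contradicts Theorem \ref{const}.

In view of Theorem \ref{main}, it remains to raise the dimension. Let $\bar\rho$ be a non-liftable representation of $G_K$, with $K$ of characteristic zero. Let $\epsilon$ be the quadratic character of $K(\sqrt u)/K(u)$. We claim that the representation $\bar\rho\oplus\epsilon^{\oplus j}$ of $G_{K(u)}$ does not lift, for any $j\geq1$. Restrict a lift to $G_{K((u))}=\widehat\Z(1)\rtimes G_K$. The pro-$2$ part of $\widehat\Z(1)$ is normal and has image of order $2$. Its invariants thus form a $G_K$-stable direct summand, which lifts $\bar\rho$. This is a contradiction.
\end{proof}

Our last result has a purely local proof. Its positive half is the theorem of Luo \cite[Theorem 1.1]{L2}: if $K$ is a global field, every representation of $G_K$ over a finite field has a lift to characteristic zero.

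\begin{thm}\label{fg}
Let $p$ be an odd prime, and let $K$ be a finitely generated field of characteristic $\neq p$. If $K$ is neither finite nor global, then for every finite field $k\supsetneq\F_p$, some representation $G_K\lra\GL_3(k)$ has no lift to characteristic zero.

Consequently, all representations of $G_K$ over finite fields of characteristic $p$ lift to characteristic zero if and only if $K$ is a finite field or a global field.
\end{thm}

\begin{proof}
Finite fields have a free absolute Galois group, so only the first assertion needs proof. Let $S$ be a regular scheme of finite type over $\Z[\frac1p]$ with function field $K$. It has dimension $n\geq2$. After blowing up a closed point, we may assume that some closed point $s$ has a residue field $\F_q$ containing $\mu_p$. Then $s$ splits completely in the \'etale cover $S'=S\times\mathrm{Spec}\,\Z[\frac1p,\mu_p]$. Choose functions $a_1,\dots,a_n$ on $S'$ which form a regular system of parameters at one point above $s$, and take the value $1$ at the others. Let $\kappa_1,\kappa_2:G_K\lra\F_p$ be the corestrictions of the Kummer characters of $a_1$ and $a_2$.

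Over the henselization of $S$ at $s$, they are the Kummer characters of $a_1$ and $a_2$. The parameters $a_i$ define a valuation with group $\Z^n$ and residue field $\F_q$. The maximal pro-$p$ quotient of its decomposition group contains commuting elements $\iota_1,\iota_2$ with $\kappa_i(\iota_j)=\delta_{ij}$, and an element $\varphi$ with $\varphi\iota_j\varphi^{-1}=\iota_j^q$.

Let $J$ be the nilpotent Jordan block of size $3$, and let $\lambda\in k\setminus\F_p$. With $\exp(N)=1+N+N^2/2$, put
$$\bar\rho=\exp\big(\kappa_1J+\kappa_2(\lambda J+J^2)\big).$$
Suppose that $\rho$ is a lift. It has pro-$p$ image, so the matrices $M_j=\rho(\iota_j)$ are defined. They commute, and their eigenvalues are $p$-power roots of unity. Enlarge $E$ to contain these. By Nakayama's lemma, $M_1$ has a cyclic vector. Hence $M_2=f(M_1)$, for a polynomial $f$ over $\cO$, and $f'(1)$ reduces to $\lambda$.

If $M_1$ had two distinct eigenvalues $\zeta$ and $\zeta'$, then $(f(\zeta)-f(\zeta'))/(\zeta-\zeta')$ would reduce to $\lambda$. But if a quotient of two differences of $p$-power roots of unity is a unit, its reduction lies in $\F_p$. Therefore $M_j=\zeta_j\exp(N_j)$, where $\zeta_j$ is a root of unity, and $N_1,N_2$ are nilpotent matrices reducing to $J$ and $\lambda J+J^2$. We have $N_2=aN_1+bN_1^2$, where $b$ reduces to $1$. Conjugation by $\rho(\varphi)$ multiplies both $N_1$ and $N_2$ by $q$, so $b(q^2-q)=0$. This is absurd.
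\end{proof}

\end{document}
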